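# Prescribing the local density of the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\lambda>0$ and every integer $m\ge0$, we prove that a positive proportion of the intervals $(n,n+\lambda\log n]$ contain exactly $m$ primes. This is the order of magnitude predicted by the Poisson conjecture. We also prove that the limit points of normalized prime gaps have lower density at least $4/9$, even when only limit points approached with positive frequency are counted, and that arbitrarily long chains of large gaps have positive density. All three results follow from one theorem: after a reweighting of the integers that is bounded in $L^2$, the primes in a window of logarithmic length can be given any prescribed density profile.

## 1. Introduction

Let $p_i$ be the $i$th prime and put $g_i=(p_{i+1}-p_i)/\log p_i$. The Poisson conjecture asserts that
$$\#\{n\le X:\pi(n+\lambda\log n)-\pi(n)=m\}\sim X\,\frac{\lambda^me^{-\lambda}}{m!},\tag{1}$$
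and that the $g_i$ are exponentially distributed. Gallagher [Ga] deduced (1) from a uniform Hardy–Littlewood conjecture.

### Prime counts

Unconditionally, Freiberg [Fr1] showed that the left side of (1) is at least $X^{1-o(1)}$ for all $\lambda$ and $m$. Building on Maynard [May2], Mastrostefano [Mas] obtained a positive proportion when $\lambda$ is sufficiently small in terms of $m$. Sono [So] made that result quantitative; see also the account in [Fr2].

Recently OpenAI [O1] proved that $g_i>\lambda$ holds with positive lower density for every $\lambda$. This gives a positive proportion in (1) for $m=0$, and the case $m=1$ can be extracted from the proof. We treat all $\lambda$ and $m$. Throughout, $C$ denotes a sufficiently large absolute constant.

**Theorem 1.** *For every $\lambda>0$ and every integer $m\ge0$,*
$$\liminf_{X\to\infty}\frac1X\#\{n\le X:\pi(n+\lambda\log n)-\pi(n)=m\}\ \ge\ (2+1/\lambda)^{-\exp(C(1+\lambda+m))}.$$

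### The distribution of gaps

Erdős conjectured that the set $\mathcal L$ of limit points of $(g_i)$ contains every positive real. Banks, Freiberg and Maynard [BFM] showed that $\mathcal L$ has lower density at least $1/8$, and Pintz [Pi] obtained $1/4$. The best bound I know of is Merikoski's [Me]: $|\mathcal L\cap[0,T]|\ge T/3$ for all $T$, where $|\cdot|$ is Lebesgue measure. These proofs work in sparse Erdős–Rankin progressions and do not produce a positive proportion of the gaps.

Let $\mu_X$ be the probability distribution of $g_i$ when $p_i\le X$ is chosen uniformly. These measures have bounded mean, so they form a tight family. Call any weak limit along a sequence $X\to\infty$ a *limiting gap law*.

**Theorem 2.** *Every limiting gap law $\mu$ satisfies*
$$\liminf_{T\to\infty}\frac{|\operatorname{supp}\mu\cap[0,T]|}{T}\ge\frac49.$$
*In particular, $\mathcal L$ has lower density at least $4/9$.*

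If $t\in\operatorname{supp}\mu$, then every neighbourhood of $t$ contains $g_i$ for a set of $i$ of positive upper density.

Maier [Mai] proved that arbitrarily long chains of large gaps occur infinitely often; see also [FMT]. We show that they have positive density. The case $r=1$ below is a quantitative form of [O1].

**Theorem 3.** *For every integer $r\ge1$ and real $\lambda\ge1$, the indices $i$ with $\min(g_i,\dots,g_{i+r-1})>\lambda$ have lower density at least $\exp(-\exp(Cr^2\lambda))$.*

The asymptotic (1) and Erdős's conjecture themselves remain open.

### The main theorem

Given $T\ge1$ and integers $x<n\le2x$, put
$$\Pi_n=\{(p-n)/\log x:\ p\text{ prime},\ n<p\le n+T\log x\}\subset(0,T].$$
Let $N(I)$ be the number of points of $\Pi_n$ in $I$. Let $N_2(E)$ be the number of ordered pairs of distinct points of $\Pi_n$ in $E\subset(0,T]^2$.

**Theorem 4.** *There is an absolute constant $\kappa<4$ with the following property. Fix $T\ge1$, $0<\varepsilon\le1/2$ and a step function $\rho:(0,T]\to[0,\infty)$. Put $M=\int\rho$. There are probability measures $\nu_x$ on the integers $n\in(x,2x]$, with expectation $\langle\cdot\rangle$, such that the following hold for each fixed finite union of intervals $I$, each fixed finite union of rectangles $E$, and all large $x$.*

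(a) $\displaystyle\Big|\langle N(I)\rangle-\int_I\rho\Big|\le\varepsilon.$

(b) $\displaystyle\langle N_2(E)\rangle\le\kappa\iint_E\rho(u)\rho(v)\,du\,dv+\varepsilon.$

(c) *Every set $\mathcal N$ of integers in $(x,2x]$ satisfies*
$$\#\mathcal N\ge x\,\nu_x(\mathcal N)^2\,(2+\sup\rho)^{-\varepsilon^{-C}\exp(C(T+M))}.$$

### Method and sources

The measure $\nu_x$ is proportional to the square of a truncated product, with one factor for each shift $h\le T\log x$. That factor is designed to have mean $1$ and to equal $\sqrt{\rho(h/\log x)}$ when $n+h$ is prime. Spreading each factor over $J$ dyadic scales reduces the exponent of distribution it needs by a factor $J$. This is the logarithmic gain of the Maynard–Tao sieve [May1].

The idea of suppressing primes by a signed sum over sets of shifts, and then removing the weight by a fourth moment, comes from [O1]; compare [GY] and [O2]. The product form used here enhances and suppresses primes simultaneously, with explicit constants.

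The second-moment approach to limit points is from [BFM] and [Pi]. Merikoski saw the value of a pair constant below $4$ and obtained one from Chen's sieve. We obtain it by enlarging the support of a Selberg sieve using dense divisibility, in the spirit of [Po] and [O3]. The step from $1/3$ to $4/9$ combines a counting argument from graph theory [Fa] with a theorem of Eberhard, Green and Manners [EGM].

## 2. Deduction of Theorems 1–3

We use two consequences of Theorem 4. Write $M_I=\int_I\rho$. We have $\langle N(I)\rangle\le m+\langle N(I)\mathbf 1_{N(I)>m}\rangle$ and $N(I)^2=N(I)+N_2(I\times I)$. If $M_I>m+\varepsilon$, Cauchy–Schwarz therefore gives
$$\nu_x(N(I)>m)\ge\frac{(M_I-m-\varepsilon)^2}{\kappa M_I^2+M_I+2\varepsilon}.\tag{2}$$
The right side exceeds $1/6$ when $M_I=10(m+1)$ and $\varepsilon=1/100$.

Next, cover the strip $|u-v|\le\delta$ in $(0,T]^2$ by finitely many rectangles inside $|u-v|\le2\delta$. Part (b) gives
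$$\nu_x(\text{two points of }\Pi_n\text{ are at distance}\le\delta)\le16\,\delta M\sup\rho+\varepsilon.\tag{3}$$

In each proof below, $X$ is large, $x=\lfloor X/3\rfloor$ and $L=\log x$.

### Proof of Theorem 1

Take $\varepsilon=1/100$, $T=2\lambda+1$, $M=10(m+1)$, and
$$\rho=\frac{2M}{\lambda}\mathbf 1_{(0,\lambda/2]},\qquad \delta=\min\Big(1,\frac{\lambda}{3200M^2}\Big).$$
Let $\mathcal N$ be the set of $n$ for which $\Pi_n$ has more than $m$ points, all lying in $(0,\lambda/2]$ and at mutual distances greater than $\delta$. By (2), (3), and (a) applied to $(\lambda/2,T]$,
$$\nu_x(\mathcal N)\ge\frac16-\frac3{100}>\frac1{10}.$$

For $n\in\mathcal N$, let $q_1<\dots<q_s$ be the primes in $(n,n+TL]$. Take any integer $n'\in[q_{s-m},q_{s-m}+\delta L)$. Exactly $m$ of the $q_j$ exceed $n'$. For large $x$,
$$q_s\le n'+\lambda\log n'\le n+(\lambda/2+1)L+\lambda\log(3x)\le n+TL.$$
So $(n',n'+\lambda\log n']$ contains exactly $m$ primes.

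Each $n\in\mathcal N$ gives at least $\delta L$ such integers $n'\le X$, and each $n'$ arises from at most $TL$ values of $n$. We obtain at least $(\delta/T)\#\mathcal N$ integers $n'$. Part (c) now gives the stated bound, after enlarging $C$. ∎

### Proof of Theorem 3

Take $\varepsilon=1/100$, $M=10(r+1)$, $T=3200\lambda M^2$, $\rho=M/T$ and $\delta=2\lambda$. By (2) and (3), there is a set $\mathcal N$ with $\nu_x(\mathcal N)>1/10$ on which $(n,n+TL]$ contains at least $r+1$ primes, at mutual distances greater than $2\lambda L$.

The first of these primes begins a chain of the required kind. Each prime arises from at most $TL$ values of $n$, so at least $\#\mathcal N/(TL)$ primes up to $X$ begin such a chain. Apply (c) and the prime number theorem. ∎

### Proof of Theorem 2

Say that $\Gamma\subset[0,\infty)$ has the *four-point property* if, for all reals $\beta_1<\beta_2<\beta_3<\beta_4$, some difference $\beta_b-\beta_a$ with $a<b$ lies in $\Gamma$. Theorem 2 follows from the next two lemmas.

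**Lemma 5.** *The support of every limiting gap law $\mu$ has the four-point property.*

*Proof.* Assume $\beta_1=0$. Choose $0<\delta\le1$ so small that the intervals $I_a=(\beta_a,\beta_a+\delta]$ are disjoint. Take $T=\beta_4+1$. Let $\rho=M_0/\delta$ on these intervals and $\rho=0$ elsewhere.

Since $\kappa<4$, (2) shows that we can choose constants $c>0$, $M_0$ and $\varepsilon<c/3$ such that $\nu_x(N(I_a)>0)\ge1/4+c$ for each $a$. The expected number of occupied intervals is then at least $1+4c$. Hence two or more are occupied with probability at least $4c/3$. By (a), a point lies outside $\bigcup I_a$ with probability at most $\varepsilon$.

Thus, with probability at least $c$, two *consecutive* points of $\Pi_n$ lie in different intervals. The corresponding $g_i$ lies in the closed $2\delta$-neighbourhood $F_\delta$ of $\{\beta_b-\beta_a:a<b\}$. By (c) this happens for $\gg x$ values of $n$, and each gap arises from at most $TL$ of them. So $\liminf_X\mu_X(F_\delta)>0$.

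As $F_\delta$ is closed, $\mu(F_\delta)>0$. Let $\delta\to0$ and use that $\operatorname{supp}\mu$ is closed. ∎

**Lemma 6.** *A closed set $\Gamma\subset[0,\infty)$ with the four-point property has lower density at least $4/9$.*

*Proof.* We use [EGM, Theorem 6.2]: if $A\subset[0,1]$ is open and $|A-A|\le4|A|-\epsilon$, then $A$ has density at least $1/2+\epsilon/7$ on some interval of length $\gg_\epsilon1$.

Put $B=(0,\infty)\setminus\Gamma$ and $\ell(T)=|\Gamma\cap[0,T]|$. We may assume that the open set $B$ contains a point $\beta$. Fix a set $0=v_1<\dots<v_r$ of largest possible size whose positive differences all lie in $B$. Then $2\le r\le3$. For large $T$, define the open sets
$$A_i=\{t\in(v_r,T):t-v_j\in B\text{ for all }j\ne i\}.$$

No two points of $A_i$ differ by an element of $B$, since they could replace $v_i$ and contradict maximality. This has two consequences. First, $|A_i-A_i|\le2\ell(T)$. Second, $A_i$ is disjoint from $A_i+\beta$, so $|A_i\cap I|\le(|I|+\beta)/2$ for every interval $I$.

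For fixed $\epsilon$ and large $T$, the second fact shows that $A_i/T$ fails the conclusion of the quoted theorem. Hence $4|A_i|\le|A_i-A_i|+o(T)$, and so
$$|A_i|\le\ell(T)/2+o(T).$$

For each $t\in(v_r,T)$, maximality gives an $i$ with $t-v_i\in\Gamma$. If there is only one such $i$, then $t\in A_i$. Therefore
$$\sum_{i=1}^r\big(\mathbf 1_\Gamma(t-v_i)+\mathbf 1_{A_i}(t)\big)\ge2.$$
Integration gives $\frac{3r}2\ell(T)\ge2T-o(T)$. Since $r\le3$, the lemma follows. ∎

The four-point property alone cannot give more than $1/2$, as the set of reals within $1/4$ of an integer shows.

## 3. A random model

It remains to prove Theorem 4. From now on $T,\rho,\varepsilon$ are fixed and $x\to\infty$. Implied constants may depend on fixed parameters, but $C_0,C_1,\dots$ are absolute. Define the absolute constants
$$\alpha=\frac1{1000},\qquad \gamma=\frac{(\log1.001)^{500}}{4000\cdot500!},\qquad\theta=\frac\gamma4,\qquad\kappa=\frac4{1+\gamma}.$$
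Put
$$L=\log x,\quad z=\exp\sqrt L,\quad P=\prod_{p\le z}p,\quad V=\frac{\varphi(P)}P,\quad K=VL\asymp\sqrt L.$$
Let $\mathcal Q$ be the set of squarefree integers whose prime factors all lie in $(z,x]$, including $1$. Write $\tau$ for the divisor function and $\omega$ for the number of distinct prime factors. Let $\vartheta(n)=\log n$ if $n$ is prime, and $\vartheta(n)=0$ otherwise.

### 3.1. Quoted results

**The fundamental lemma** [IK, Lemma 6.3]. Let $B_p$ ($p\le z$) be subsets of a finite measure space. Let $f$ be multiplicative, with $0\le f(p)\le\min(2k/p,1-1/p)$. Suppose $\bigcap_{p\mid e}B_p$ has mass $X_0f(e)+r_e$ for each $e\mid P$. Then, for $u\ge1$, the mass outside all the $B_p$ is
$$X_0\prod_{p\le z}(1-f(p))\,\big(1+O_k(\exp(-u))\big)+O\Big(\sum_{e\mid P,\ e\le z^u}|r_e|\Big).$$

In particular, $\#\{r\le y:(r,P)=1\}\sim Vy$ uniformly for $y\ge\exp(L^{3/4})$. Only $O(y/z)$ of these $r$ are not squarefree, and $r/\varphi(r)=1+O(L/z)$ for those with $r\le x$. By Mertens' theorem, the $r\in\mathcal Q$ below $\exp(L^{3/4})$ have $\sum1/\varphi(r)\ll L^{1/4}=o(K)$. Partial summation gives
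$$\sum_{r\in\mathcal Q,\ r\le x^u}\frac1{\varphi(r)}=(u+o(1))K\qquad(0<u\le1\text{ fixed}).\tag{4}$$

**Gallagher's average** [Ga]. Let $\mathfrak S(\mathcal H)=\prod_p(1-\#(\mathcal H\bmod p)/p)(1-1/p)^{-\#\mathcal H}$. For fixed $r$, the sum of $\mathfrak S(\{h_1,\dots,h_r\})$ over distinct $h_1,\dots,h_r\in[1,H]$ is asymptotic to $H^r$.

**Primes in progressions.** Let $\mathcal D$ be the set of squarefree $q$ such that either

- $q\le x^{1/2-\theta}$, or
- $q\le x^{1/2+2\alpha}$ and consecutive divisors of $q$ have ratio at most $x^\alpha$.

Put
$$R(q,a)=\sum_{x<n\le2x,\ n\equiv a\ (q)}\vartheta(n)-\frac x{\varphi(q)}.$$
For every fixed $B$, uniformly in integers $a$ with no prime factor up to $x$,
$$\sum_{q\in\mathcal D}|R(q,a)|\ll xL^{-B}.\tag{5}$$

For moduli of the first kind this is the Bombieri–Vinogradov theorem. For those of the second kind it is the estimate $\mathrm{MPZ}^{(1)}[\alpha,\alpha]$ of [Po, Claim 2.3]. That estimate follows from [Po, Lemma 2.7 and Theorem 2.8(i),(iv)] with $\sigma=0.17>1/6$, since $69\alpha+5\sigma<1$ and $82\alpha<1$. We have evaluated the main term by the prime number theorem and dropped proper prime powers, which contribute $O(x^{9/10})$.

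### 3.2. The model

A *site* is an integer $1\le h\le TL$. For an integer $n$, define
$$s_h=\mathbf 1_{(n+h,P)=1},\qquad\eta_{p,h}=\mathbf 1_{p\mid n+h}\quad(z<p\le x).$$
Write $\mathbb E_x$ for the uniform average over $x<n\le2x$.

We also regard these symbols as random variables, with expectation $\mathbb E$. Choose $b$ uniformly modulo $P$ and put $s_h=\mathbf 1_{(b+h,P)=1}$. Let the $\eta_{p,h}$ be Bernoulli variables of mean $1/p$, independent of each other and of $b$.

**Lemma 7.** *For a fixed step function $f$ on $(0,T]$, the random variable $K^{-1}\sum_hs_hf(h/L)$ tends to $\int f$ in $r$th mean for every $r<\infty$.*

*Proof.* It suffices to treat the indicator of an interval $I$ of positive length. Since $z>TL$, for distinct sites we have
$$\mathbb E\,s_{h_1}\cdots s_{h_r}=(1+O(1/z))V^r\,\mathfrak S(\{h_1,\dots,h_r\}).$$
By Gallagher's average, the $r$th factorial moment of $\sum_{h/L\in I}s_h$ is asymptotic to $(K|I|)^r$. Since $K\to\infty$, all moments of the normalized sum tend to those of the constant $|I|$. So its even moments about $|I|$ tend to zero. ∎

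For $d\in\mathcal Q$ put $\eta_{d,h}=\prod_{p\mid d}\eta_{p,h}$. A *monomial* is a product $\prod_{h\in S}s_h\eta_{d_h,h}$, where $S$ is a set of sites and $d_h\in\mathcal Q$. Its *modulus* is $d=\prod d_h$. A product of monomials is a monomial, whose modulus divides the product of the moduli.

A linear combination of monomials is *tame* if, for some fixed $k\ge 1$, each monomial in it has $\#S\le k$, modulus $d\le x^{2/3}$, and coefficient at most $(L\tau(d))^k$ in absolute value.

**Lemma 8 (transfer).** *Let $F$ be tame.*

(i) *We have $\mathbb E_xF=\mathbb EF+O(L^{-10})$.*

(ii) *Suppose $F$ does not involve the site $h_0$. Suppose also that $de\in\mathcal D$ whenever $d$ is a squarefree modulus occurring in $F$, $e\mid P$ and $e\le x^\theta$. Then*
$$\mathbb E_x[\vartheta(n+h_0)F]=V^{-1}\mathbb E[s_{h_0}F]+O(L^{-10}).$$

*The implied constants depend only on $k$.*

*Proof.* There are $L^{O(1)}$ sets $S$. So it suffices to fix $S$ and save an arbitrary power of $L$. At most $\tau(d)^k$ tuples $(d_h)$ have a given product $d$.

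If $d$ is not squarefree, some prime $p>z>TL$ divides two of the $d_h$. The monomial then vanishes at every integer $n$. In the model, such monomials contribute at most
$$L^{k}\sum_{p>z}\ \sum_{d\le x,\ p^2\mid d}\frac{\tau(d)^{2k}}d\ll\frac{L^{O(1)}}z.$$
This is negligible, even after division by $V$. So assume $d$ is squarefree.

(i) The conditions $d_h\mid n+h$ put $n$ in one class modulo $d$. The conditions $s_h=1$ remove a proportion $f(p)=\#(S\bmod p)/p$ of the classes modulo each $p\le z$. The model expectation of the monomial is $d^{-1}\prod_{p\le z}(1-f(p))$.

If some $f(p)=1$, both sides vanish. Otherwise apply the fundamental lemma with $X_0=x/d$, $z^u=x^\theta$ and $|r_e|\le k^{\omega(e)}$. After summing over monomials and dividing by $x$, the error is
$$\ll L^{O(1)}\exp(-\theta\sqrt L)+x^{-1/3+\theta+o(1)}.$$

(ii) Put $n'=n+h_0$. We may let $n'$ range over $(x,2x]$, at a total cost $x^{-1/3+o(1)}$. Let $\Omega_p$ be the set of nonzero classes modulo $p$ among the $h_0-h$, $h\in S$. For squarefree $q$, let $\Omega_q$ be the corresponding product set modulo $q$.

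Since $0<|h_0-h|<z$, the conditions $d_h\mid n+h$ put $n'$ in one reduced class belonging to $\Omega_d$. For prime $n'$, the conditions $s_h=1$ say that $n'\bmod p\notin\Omega_p$ for all $p\le z$. With $f(p)=\#\Omega_p/(p-1)$, the model expectation of the monomial, conditional on $s_{h_0}=1$, is $d^{-1}\prod_{p\le z}(1-f(p))$.

Again both sides vanish if some $f(p)=1$. Otherwise apply the fundamental lemma with weights $\vartheta(n')$, $z^u=x^\theta$ and $X_0=x/\varphi(d)=(1+O(L/z))x/d$. The main terms agree as in (i). The remainders satisfy
$$|r_e|\le R^*(de),\qquad R^*(q):=\sum_{a\in\Omega_q}|R(q,a)|.$$
Since $q=de$ determines $d$ and $e$, it remains to bound $\sum_{q\in\mathcal D}\tau(q)^{2k}R^*(q)$.

Independently for each $p\le x$, choose $a\bmod p$ uniformly from $\Omega_p$, taking $a\equiv1$ if $\Omega_p$ is empty. Each class of $\Omega_q$ occurs with probability at least $k^{-\omega(q)}$. Averaging (5) over $a$ gives
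$$\sum_{q\in\mathcal D}k^{-\omega(q)}R^*(q)\ll xL^{-B}.$$
We also have the trivial bound $R^*(q)\ll k^{\omega(q)}xL/q$. By Cauchy–Schwarz,
$$\sum_{q\in\mathcal D}\tau(q)^{2k}R^*(q)\ll xL^{O_k(1)-B/2}.$$
As $B$ is arbitrary, this completes the proof. ∎

## 4. Divisor sums at one site

For $r\in\mathcal Q$ define
$$\xi_{r,h}=\prod_{p\mid r}\frac{1-p\,\eta_{p,h}}{p-1}=\frac1{\varphi(r)}\sum_{d\mid r}(-1)^{\omega(d)}d\,\eta_{d,h}.$$
In the model, $\mathbb E\,\xi_{r,h}\xi_{r',h}=\mathbf 1_{r=r'}/\varphi(r)$. At an integer $n>x$ with $n+h$ prime, $\xi_{r,h}=1/\varphi(r)$.

Suppose $|y(r)|\le1$ and $G\gg K$. By (4), the coefficient of each $\eta_{d,h}$ in $G^{-1}\sum_{r\in\mathcal Q,\,r\le x}y(r)\xi_{r,h}$ is $O(1)$. This applies to both constructions below.

### 4.1. Dyadic pieces

Fix a smooth $\psi:\mathbb R\to[0,1]$, supported in $(1/2,1)$ and equal to $1$ on $[0.6,0.9]$. For fixed $j\ge1$, put $t_j=2^{-j}$, $y_j(r)=\psi(\log r/(t_jL))$ and
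$$G_j=\sum_{r\in\mathcal Q}\frac{y_j(r)}{\varphi(r)},\qquad U_{j,h}=\frac1{G_j}\sum_{r\in\mathcal Q}y_j(r)\xi_{r,h}.$$
By (4), $G_j\ge t_jK/4$ for large $x$. The sum $U_{j,h}$ involves only $d\le x^{t_j}$, and it equals $1$ when $n+h$ is prime.

**Lemma 9.** *For large $x$, the $U_{j,h}$ have mean zero and are orthogonal for distinct $j$. Moreover,*
$$v_j:=\mathbb E\,U_{j,h}^2\le\frac4{t_jK},\qquad\mathbb E\,U_{j,h}^4\le\frac{C_1}{t_jK}.$$

*Proof.* The $y_j$ have disjoint supports and vanish at $1$. This gives the first sentence. Since $y_j^2\le y_j$, we have $v_j\le1/G_j$.

For the fourth moment, put $\ell=t_jL$ and write $\psi(u)=\int\widehat\psi(w)\exp(iwu)\,dw$, where $\widehat\psi$ decays rapidly. Then
$$G_jU_{j,h}=\int\widehat\psi(w)\prod_{z<p\le x^{t_j}}\big(1+p^{iw/\ell}\xi_{p,h}\big)\,dw.$$
The factors are independent. Since $\xi_{p,h}$ is $-1$ with probability $1/p$ and $1/(p-1)$ otherwise,
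$$\mathbb E\,|1+p^{iw/\ell}\xi_{p,h}|^4\le(1-1/p)^{-3}+|1-p^{iw/\ell}|^4/p.$$
We have $|1-p^{iw/\ell}|\le\min(2,|w|\log p/\ell)$. Splitting at $\log p=\ell/(2+|w|)$ and using Mertens' estimates gives
$$\sum_{p\le x^{t_j}}\frac{|1-p^{iw/\ell}|^4}p\le16\log(2+|w|)+O(1).$$
So the product has fourth absolute moment
$$\ll(\ell/\log z)^3(2+|w|)^{16}\ll(t_jK)^3(2+|w|)^{16}.$$
Minkowski's inequality gives $\mathbb E\,U_{j,h}^4\ll(t_jK)^3/G_j^4\ll1/(t_jK)$. All constants in this calculation are absolute. ∎

### 4.2. A prime majorant with constant below 4

Call an integer *smooth* if it has no prime factor above $x^\alpha$. Define the divisor-closed set
$$\mathcal R=\{r\in\mathcal Q:r\le x^{1/4-2\theta}\}\cup\{r\in\mathcal Q:r\le x^{1/4+\alpha/2},\ r\text{ smooth}\}.$$
Put
$$G=\sum_{r\in\mathcal R}\frac1{\varphi(r)},\qquad Y_h=\frac1G\sum_{r\in\mathcal R}\xi_{r,h}.$$
Then $s_hY_h^2$ is nonnegative and equals $1$ when $n+h$ is prime.

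**Lemma 10.** *For large $x$, we have $\mathbb E\,Y_h^2\le\kappa/K$. Moreover, if $d,d'\in\mathcal R$, $f\le x^{3\theta}$ and $q=[d,d']f$ is squarefree, then $q\in\mathcal D$.*

*Proof.* By orthogonality, $\mathbb E\,Y_h^2=1/G$. By (4), the first part of $\mathcal R$ contributes $(1/4-2\theta+o(1))K$ to $G$.

Now multiply any $r_0\in\mathcal Q$ with $r_0\le x^{1/4000}$ by $500$ distinct primes from $(x^{1/2000},x^{1.001/2000}]$. The resulting integers are distinct, are smooth, and lie in $(x^{1/4},x^{1/4+\alpha/2}]$. By (4) and Mertens' theorem, they contribute $(\gamma+o(1))K$. As $2\theta=\gamma/2$, we get $G\ge(1+\gamma)K/4=K/\kappa$.

For the second claim, note that $3\theta\le\alpha$. So $f$ is smooth and $q\le x^{1/2+2\alpha}$. We may assume $q>x^{1/2-\theta}$. Then one of $d,d'$ exceeds $x^{1/4-2\theta}$ and is therefore smooth.

Let $u$ be the product of the prime factors of $q$ above $x^\alpha$. It divides the other of $d,d'$, so $u\le x^{1/4-2\theta}\le q/u$. Since $q/u$ is smooth, there is a chain of its divisors from $1$ to $q/u$ with successive ratios at most $x^\alpha$. Multiplying by $u$ gives such a chain from $u$ to $q$. The ranges of the two chains overlap, so $q\in\mathcal D$. ∎

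## 5. Proof of Theorem 4

### 5.1. The weight

Let $C_0$ be a large absolute constant, and put
$$J=\lceil C_0(T+M+\log(1/\varepsilon))\rceil,\qquad\rho_h=\rho(h/L),\qquad a_h=\frac{\sqrt{\rho_h}-1}J.$$
A *configuration* is a map $\sigma$ from the sites to $\{0\}\cup\{J+1,\dots,2J\}$. Define
$$t(\sigma)=\sum_{\sigma(h)\ne0}t_{\sigma(h)},\qquad X_\sigma=\prod_{\sigma(h)\ne0}a_hs_hU_{\sigma(h),h},\qquad Z=\sum_{t(\sigma)\le\theta}X_\sigma.$$
Thus $Z$ is a truncation of $\prod_h\big(1+a_hs_h\sum_{J<j\le2J}U_{j,h}\big)$. We take $\nu_x(\{n\})$ proportional to $Z(n)^2$; the total mass is positive by (10) below.

A configuration with $t(\sigma)\le\theta$ uses at most $4^J$ sites, and the monomials of $X_\sigma$ have modulus at most $x^\theta$. There are $L^{O(1)}$ such configurations. By the coefficient bound in Section 4, $Z^2$ and $Z^4$ are tame.

For a set $A$ of at most two sites, let $Z_A$ be obtained from $Z$ by setting $s_h=U_{j,h}=1$ for all $h\in A$ and all $j$. Then $Z_A$ does not involve the sites in $A$, its square is tame, and
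$$Z(n)=Z_A(n)\quad\text{if }n+h\text{ is prime for every }h\in A.\tag{6}$$

### 5.2. Second moments in the model

Write $W=K^{-1}\sum_hs_h$.

**Lemma 11.** *There are a number $D=D(x)$ with $1\le D\ll1$, and an event $\mathcal G$ depending only on $b$ and of probability $1-o(1)$, such that the following hold uniformly for $\#A\le2$. On $\mathcal G$,*
$$\Big|D^{-1}\mathbb E[Z_A^2\mid b]-\prod_{h\in A}\rho_h\Big|\le C_2\,2^{-J}\prod_{h\in A}(1+\rho_h).$$
*For every $b$, we have $\mathbb E[Z_A^2\mid b]\ll(1+W)^{4^J}$.*

*Proof.* Separating the sites in $A$ gives
$$Z_A=\sum_{\sigma|_A=0}w_A(t(\sigma))X_\sigma,\qquad w_A(u)=\sum_{\substack{\operatorname{supp}\sigma'\subset A\\ t(\sigma')\le\theta-u}}\ \prod_{\sigma'(h)\ne0}a_h.$$
We have $w_A(u)=0$ for $u>\theta$, and always
$$|w_A(u)|\le\prod_{h\in A}(1+J|a_h|)\le\prod_{h\in A}(2+\sqrt{\rho_h}).$$
Every $\sigma'$ supported in $A$ has $t(\sigma')\le2^{-J}\le\theta/2$. Therefore
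$$w_A(u)=\prod_{h\in A}(1+Ja_h)=\prod_{h\in A}\sqrt{\rho_h}\qquad(u\le\theta/2).\tag{7}$$

Conditional on $b$, distinct sites are independent. By Lemma 9 the $X_\sigma$ are orthogonal, so
$$\mathbb E[Z_A^2\mid b]=\sum_{\sigma|_A=0}w_A(t(\sigma))^2\prod_{\sigma(h)\ne0}s_ha_h^2v_{\sigma(h)}.\tag{8}$$
Put $v=\sum_{J<j\le2J}v_j\ll1/K$. Only configurations using at most $4^J$ sites contribute to (8), and $v\sum_hs_ha_h^2\ll W$. This proves the last assertion of the lemma.

Let $M'=\int(\sqrt\rho-1)^2\le T+M$. By Lemma 7, there is an event $\mathcal G$ of probability $1-o(1)$ on which, uniformly,
$$W=T+o(1),\qquad K^{-1}\sum_hs_ha_h^2=M'/J^2+o(1).$$
Put $D=\exp(vKM'/J^2)$. Taking logarithms shows that on $\mathcal G$, uniformly in $A$,
$$D_A(b):=\prod_{h\notin A}(1+s_ha_h^2v)=(1+o(1))D.$$

The right side of (8) is $D_A(b)$ times the mean of $w_A(t(\sigma))^2$ for a random configuration $\sigma$ with independent coordinates. Here $\sigma|_A=0$, and for $h\notin A$ and $J<j\le2J$, the value $\sigma(h)=j$ has probability $s_ha_h^2v_j/(1+s_ha_h^2v)$.

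On $\mathcal G$, Lemma 9 bounds the mean of $t(\sigma)$ by
$$\sum_hs_ha_h^2\sum_{J<j\le2J}t_jv_j\le\frac{4J}K\sum_hs_ha_h^2\le\frac{5(T+M)}J\le\frac\theta4,$$
provided $C_0\ge20/\theta$. Each independent summand of $t(\sigma)$ lies in $[0,2^{-J}]$, so the variance is at most $2^{-J}\theta/4$. By Chebyshev's inequality, $t(\sigma)>\theta/2$ has probability at most $(4/\theta)2^{-J}$. The lemma now follows from (7) and the bound for $|w_A|$. ∎

Put $\varepsilon'=\varepsilon/(100(1+M)^2)$. If $C_0$ is large enough, then $C_22^{-J}(T+M)^2\le\varepsilon'/2$.

Let $r\in\{0,1,2\}$, and let $E\subset(0,T]^r$ be a fixed finite union of boxes. We claim that, for large $x$,
$$\Bigg|\frac1{DK^r}\sum_{\substack{h_1,\dots,h_r\text{ distinct}\\ (h_1,\dots,h_r)/L\in E}}\mathbb E\big[s_{h_1}\cdots s_{h_r}Z_{\{h_1,\dots,h_r\}}^2\big]-\int_E\rho^{\otimes r}\Bigg|\le\varepsilon'.\tag{9}$$
For $r=0$ this means $|\mathbb EZ^2/D-1|\le\varepsilon'$.

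To prove (9), condition on $b$. By Lemma 7, all moments of $W$ are bounded. So the complement of $\mathcal G$ contributes $o(1)$, by Cauchy–Schwarz and the last assertion of Lemma 11.

On $\mathcal G$, Lemma 11 gives the main term $K^{-r}\sum\prod_is_{h_i}\rho_{h_i}$. By Lemma 7 this tends in mean to $\int_E\rho^{\otimes r}$; for $r=2$, the omitted diagonal is $O(W/K)$. In the same way, the error term has mean at most $C_22^{-J}(T+M)^r+o(1)$. This proves (9).

In particular, Lemma 8(i) gives
$$|\mathbb E_xZ^2/D-1|\le\varepsilon'+o(1).\tag{10}$$

### 5.3. Proof of (a)

The moduli in $Z_{\{h\}}^2$ are at most $x^{2\theta}$, so Lemma 8(ii) applies to it. We have $\log(n+h)=(1+o(1))L$ uniformly. By (6),
$$\begin{aligned}\mathbb E_x[Z^2N(I)]&=\frac{1+o(1)}L\sum_{h/L\in I}\mathbb E_x\big[\vartheta(n+h)Z_{\{h\}}^2\big]\\&=\frac{1+o(1)}K\sum_{h/L\in I}\mathbb E\big[s_hZ_{\{h\}}^2\big]+o(1).\end{aligned}$$
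By (9) and (10), $\langle N(I)\rangle$ differs from $\int_I\rho$ by at most $2\varepsilon'(1+M)+o(1)\le\varepsilon$.

### 5.4. Proof of (b)

For distinct sites $h,h'$, (6) gives the pointwise inequality
$$Z^2\,\mathbf 1_{n+h,\ n+h'\text{ prime}}\le\frac{\vartheta(n+h)}L\,s_{h'}Y_{h'}^2Z_{\{h,h'\}}^2.$$
The polynomial $s_{h'}Y_{h'}^2Z_{\{h,h'\}}^2$ is tame and does not involve $h$. Its moduli have the form $[d,d']f$, with $d,d'\in\mathcal R$ and $f\le x^{2\theta}$. By Lemma 10, it satisfies the hypothesis of Lemma 8(ii).

In the model, $Y_{h'}$ is independent of $s_hs_{h'}Z_{\{h,h'\}}^2$. Lemmas 8 and 10 therefore give
$$\mathbb E_x\big[Z^2\,\mathbf 1_{n+h,\ n+h'\text{ prime}}\big]\le\frac\kappa{K^2}\,\mathbb E\big[s_hs_{h'}Z_{\{h,h'\}}^2\big]+O(L^{-11}).$$
Sum over $(h,h')/L\in E$, and use (9), (10) and $\iint_E\rho\otimes\rho\le M^2$. We obtain
$$\langle N_2(E)\rangle\le\kappa\,\frac{\iint_E\rho\otimes\rho+\varepsilon'}{1-\varepsilon'}+o(1)\le\kappa\iint_E\rho\otimes\rho+\varepsilon.$$

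### 5.5. Proof of (c)

Put $B=2+\sup\rho$ and $k=4^{J+1}$, so that $|a_h|\le B/J$. Expand $Z^4$ as a sum over four configurations. Each term has at most $k$ factors $a_h$ and uses at most $k$ sites. Conditional on $b$, its expectation factors over the sites.

A site used by exactly one of the four configurations contributes zero, since $\mathbb E\,U_{j,h}=0$. Suppose a site is used by $r\in\{2,3,4\}$ of them. Hölder's inequality, the bound $|U|^r\le U^2+U^4$ and Lemma 9 give
$$|\mathbb E\,U_{j_1,h}\cdots U_{j_r,h}|\le(4+C_1)4^J/K.$$
There are $\binom4rJ^r$ choices at this site, and the factor $J^r$ is cancelled by the denominator of $a_h^r$.

Summing absolute values over the set of sites used, we get
$$\mathbb E[Z^4\mid b]\le B^k\sum_{i=0}^k\frac{(C_3\,4^JW)^i}{i!}.$$
By Lemma 7, $\mathbb EW^i\to T^i$ for each $i\le k$. Hence Lemma 8(i) gives
$$\mathbb E_xZ^4\le B^k\exp(C_3\,4^JT)+o(1).$$

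Finally, (10) gives $\mathbb E_xZ^2\ge1/2$. By Cauchy–Schwarz,
$$\nu_x(\mathcal N)^2\le\frac{\#\mathcal N}x\cdot\frac{\mathbb E_xZ^4}{(\mathbb E_xZ^2)^2}\le\frac{\#\mathcal N}x\,B^{C_44^JT}.$$
By the choice of $J$, we have $C_44^JT\le\varepsilon^{-C}\exp(C(T+M))$. This proves (c) and completes the proof of Theorem 4. ∎
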